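\documentclass[10pt,a4paper,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\W}{\mathscr{W}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Kt}{\widetilde K}
\newcommand{\fl}{\mathrm{fill}}

\begin{document}

\begin{center}
{\bf\large A generic planar obstacle is determined by its scattering phase}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We ask whether a compact obstacle in the plane can be recovered from the Krein spectral shift function (scattering phase) of its exterior Dirichlet Laplacian. We prove that it can for a residual set of smooth simply connected obstacles, and for an explicit dense family. The phase on an arbitrarily short interval $(0,\delta)$ distinguishes each of these from every other compact set, apart from the obvious ambiguities. No symmetry or convexity is assumed. The proof extracts determinants of the Grunsky matrix from the low-energy expansion. It follows that a generic obstacle is also determined by the expected area of its pinned Wiener sausage.
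\end{abstract}

\section{Introduction}

Let $K$ be a nonpolar compact set in $\mathbb{R}^2=\mathbb{C}$ with complement $Y$. Write $H$ for the non-negative Laplacian in the plane and $H_Y$ for the Dirichlet Laplacian in $Y$. The spectral shift function, or scattering phase, $\xi_K$ of this pair is characterised by
\begin{equation}\label{trace}
\mathrm{Tr}\,[\,e^{-tH}-e^{-tH_Y}\,]=t\int_0^\infty e^{-t\lambda}\xi_K(\lambda)\,d\lambda\qquad(t>3/2).
\end{equation}
It takes the place of the eigenvalue counting function of a bounded domain. The exterior form of Kac's question asks whether $\xi_K$ determines $K$.

Call two sets {\em isophasal} if their phases agree on some interval $(0,\delta)$. Let $\fl(K)$ be the union of $K$ with the bounded components of $Y$. Applying an isometry, adding a polar set and passing to $\fl(K)$ all produce isophasal sets. We say that $K$ is {\em audible} if, for every nonpolar compact set $\Kt$ isophasal to $K$, the set $\fl(\Kt)$ is the union of a congruent copy of $K$ and a polar set.

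If $K$ and $Y$ are connected, then $Y$ is the image of $\{|w|>1\}$ under a unique conformal map
\[
\Psi(w)=cw+b_0+\sum_{j\geq1}b_jw^{-j},\qquad c=\mathrm{cap}\,K>0.
\]
Call $K$ a {\em smooth obstacle} if it is the closure of a Jordan domain with $C^\infty$ boundary. Equivalently, $(b_j)$ decreases rapidly and $(\Psi(w)-\Psi(w'))/(w-w')$ has no zero for $|w|,|w'|\geq1$. With the $C^\infty$ topology on $\Psi$, these obstacles form an open subset $\mathscr{O}$ of a Fr\'echet space. Call $K$ an {\em analytic obstacle} if $\Psi$ extends univalently to $\{|w|>r\}$ for some $r<1$. The principal theorem of the paper is as follows.

\begin{theorem}\label{generic}
The audible obstacles contain a dense $G_\delta$ subset of $\mathscr{O}$.
\end{theorem}

It is deduced from an explicit result.

\begin{theorem}\label{explicit}
Let $K$ be a smooth obstacle whose map $\Psi$ is a Laurent polynomial. Then $K$ is audible in each of the following cases:
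\begin{itemize}
\item[{\it (i)}] $K$ is a disc or a solid ellipse;
\item[{\it (ii)}] the last nonzero coefficient is $b_N$ with $N\geq2$, and $b_{N-e}\neq0$. Here $e:=\gcd\{j+1:\,j\geq1,\ b_j\neq0\}$ is the order of rotational symmetry of $K$, and $b_{-1}:=c$.
\end{itemize}
In particular, $K$ is audible if $N\geq2$ and $b_{N-1}b_N\neq0$.
\end{theorem}

We recall what was known; see \cite{DH} for a survey. Discs are singled out among smooth obstacles by their heat invariants, and the ball in $\mathbb{R}^3$ by its resonances \cite{HZw}. Hassell and Zelditch \cite{HZe} proved that isophasal classes of smooth planar obstacles are compact. Zelditch \cite{Ze1} treated the inverse resonance problem within a class of mirror-symmetric analytic obstacles with two components. To our knowledge, the disc was the only planar obstacle known to be determined by its phase among all smooth obstacles. For bounded domains Kac's question has a negative answer \cite{GWW}. There are positive results for analytic domains with a symmetry \cite{Ze2} and for nearly circular ellipses \cite{HeZ}, but we know of no counterpart to Theorem \ref{generic}. We do not decide whether {\em every} smooth obstacle is audible.

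Both theorems rest on new invariants. Suppose that $c=1$. The Grunsky matrix $g=(g_{ml})_{m,l\geq1}$ is the symmetric matrix defined by
\begin{equation}\label{grunsky}
\log\frac{\Psi(w)-\Psi(w')}{w-w'}=-\sum_{m,l\geq1}\frac{g_{ml}}{\sqrt{ml}}\,w^{-m}w'^{-l}.
\end{equation}
Let $g_{(p,n)}$ be its upper left block with $p$ rows and $n$ columns, and put
\[
d_{p,n}:=\det\big(I-g_{(p,n)}g_{(p,n)}^*\big)=d_{n,p},\qquad d_{0,n}:=1.
\]

\begin{theorem}\label{invariants}
Let $K$ be an analytic obstacle of capacity one and let $\Kt$ be isophasal to $K$. Then $\fl(\Kt)$ is the union of an analytic obstacle of capacity one and a polar set. This obstacle satisfies $\widetilde d_{p,n}=d_{p,n}$ for all $p,n\geq1$. In particular, $|\widetilde b_j|=|b_j|$ for all $j\geq1$.
\end{theorem}

There is a probabilistic consequence. Let $\gamma_K(t)$ be the expected area of the set swept out by $K$ along a Brownian loop of duration $t$. It equals $4\pi t$ times the trace in (\ref{trace}); see \cite{McG}, Section 8.

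\begin{corollary}\label{sausage}
Let $K$ be audible, for example as in Theorem \ref{generic} or \ref{explicit}. If $\Kt$ is a nonpolar compact set with $\gamma_{\Kt}(t)=\gamma_K(t)$ for all large $t$, then $\Kt$ is the union of a congruent copy of $K$ and a polar set.
\end{corollary}

Our starting point is the method of McGillivray \cite{McG}. He splits off the logarithmically divergent part of the free resolvent, expands the scattering matrix in a double series in $\lambda$ and $\log\lambda$, and identifies coefficients by logarithmic potential theory on an arbitrary nonpolar compact set. The first coefficients yield the capacity; see also \cite{HZe}, \cite{CD}. We keep the whole double series and treat $\log\lambda$ as an independent variable.

Section 2 shows that the phase determines an entire function of this variable. The relation between the sheets of the scattering matrix that underlies this step is known \cite{CH}. Section 3 evaluates the leading coefficients. The link between multipole moments and Grunsky coefficients appears in \cite{CKL}, and the determinants $d_{n,n}$ occur for Coulomb gases in \cite{JV}. Section 4 contains a lemma on meromorphic functions. In Section 5 we use Vekua's operators \cite{Ve} to build a determinant depending on a complex angular momentum, in the spirit of Regge \cite{Re}, and find the numbers $d_{p,n}$ at its poles. Section 6 shows that this determinant governs the higher coefficients of the double series, and proves Theorem \ref{invariants}. Theorem \ref{explicit} is proved in Section 7, and the remaining results in Section 8.

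\section{The scattering determinant}

Put $\eta:=-\log\lambda$ and let $\gamma$ be Euler's constant. By \cite{McG} Theorem 1.1,
\[
\xi_K(\lambda)=\eta^{-1}+\big(2\log\mathrm{cap}\,K-\log4+2\gamma\big)\,\eta^{-2}+o(\eta^{-2})\qquad(\lambda\downarrow0).
\]
So isophasal sets have the same capacity. Since $\xi_{aK}(\lambda)=\xi_K(a^2\lambda)$, {\em we assume from now on that this capacity is one}. The functions $\xi_K$ and $\xi_{\fl(K)}$ differ by the eigenvalue counting function of the bounded components of $Y$ (\cite{McG} Section 2), and so agree near $0$.

{\em The free resolvent.} Set $\mu:=\lambda/4$ and $h_j:=\sum_{i=1}^j1/i$. The series for the Hankel function splits the outgoing kernel as
\[
R_\lambda(x):=\frac{\imath}{4}H_0^{(1)}(\lambda^{1/2}|x|)=Q_\mu(x)+s(\lambda)\,J_0(\lambda^{1/2}|x|),
\]
where
\[
Q_\mu(x):=\sum_{j\geq0}\frac{(-\mu|x|^2)^j}{(j!)^2}\Big\{1+\frac{h_j-\log|x|}{2\pi}\Big\},\qquad
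s(\lambda):=\frac{\eta}{4\pi}+\frac{\log2-\gamma}{2\pi}-1+\frac{\imath}{4}.
\]
The kernel $Q_\mu$ is a fundamental solution of $-\Delta-4\mu$ and is entire in $\mu$. Also $Q_0=1+k$, with $k(x):=-(2\pi)^{-1}\log|x|$.

Let $\X$ be the space of distributions in $H^{-1}(\mathbb{R}^2)$ supported in $K$. Write $\langle f,u\rangle$ for the bilinear pairing with $u\in H^1_{\rm loc}$. We say that $u$ {\em vanishes on} $K$ if it annihilates $\X$; this means that $u$ belongs locally to $H^1_0(Y)$. Convolution with $Q_\mu$ defines an operator $\X\to\X'$, which is a compact perturbation of the isomorphism given by $(H+1)^{-1}$.

Let $\omega$ be the equilibrium measure of $K$. Then $k\omega$ vanishes on $K$, because the capacity is one. If $f=a\omega+f_0$ with $\langle f_0,1\rangle=0$, then
\[
\langle\bar f,Q_0f\rangle=|a|^2+\|\nabla kf_0\|_2^2 .
\]
Hence $Q_0$ is invertible, and so is $Q_\mu$ on a disc $|\mu|\leq\mu_0$.

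{\em The determinant.} With $(a)_i$ the rising factorial, introduce the regular waves
\[
v_m:=z^m\sum_{i\geq0}\frac{(-\mu|z|^2)^i}{i!\,(1+m)_i},\qquad
v_{-m}:=\bar z^m\sum_{i\geq0}\frac{(-\mu|z|^2)^i}{i!\,(1+m)_i}\qquad(m\geq0).
\]
For $l,m\in\mathbb{Z}$ put
\[
P_{lm}(\mu):=\langle Q_\mu^{-1}v_m,v_{-l}\rangle,\qquad M_{lm}:=\frac{\mu^{(|l|+|m|)/2}}{|l|!\,|m|!}\,P_{lm}.
\]
For real $\mu$ the matrix $P$ is Hermitian and $P_{-l,-m}=\overline{P_{lm}}$. Moreover $|P_{lm}|\leq C^{|l|+|m|+1}$ for $|\mu|\leq\mu_0$. Define
\begin{equation}\label{D}
D(\mu,s):=\det(I+sM)=\sum_{\mathcal{I}}\Big(\prod_{m\in\mathcal{I}}\frac{s\,\mu^{|m|}}{(|m|!)^2}\Big)\det P_{\mathcal{I}}(\mu).
\end{equation}
The sum runs over the finite sets $\mathcal{I}\subset\mathbb{Z}$, and $P_{\mathcal I}$ is the principal submatrix. The function $D$ is holomorphic for $|\mu|<\mu_0$ and $s\in\mathbb{C}$. The singular values of $M$ decay exponentially, so
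\begin{equation}\label{growth}
\log|D(\mu,s)|\leq C\log^2(2+|s|).
\end{equation}

Let $\lambda>0$ be small and let $Ec:=\sum_mc_m\mu^{|m|/2}v_m/|m|!$ for $c\in\ell^2(\mathbb{Z})$. By Graf's addition theorem, $R_\lambda=Q_\mu+s(\lambda)EE^*$ on $\X$. Also $M=E^*Q_\mu^{-1}E$. The wave $Ec-R_\lambda*(R_\lambda^{-1}Ec)$ vanishes on $K$. By the same addition theorem, its outgoing coefficients arise from its incoming ones through the scattering matrix
\[
S=I-\frac{\imath}{2}E^*R_\lambda^{-1}E=\big(I+(s-\imath/2)M\big)(I+sM)^{-1},\qquad s=s(\lambda).
\]
The Birman--Kre\u{\i}n formula $\det S=e^{-2\pi\imath\xi_K}$ (\cite{Ya} Chapter 8, \cite{McG} Section 2) therefore reads
\begin{equation}\label{BK}
e^{-2\pi\imath\,\xi_K(\lambda)}=D(\mu,s(\lambda)-\imath/2)\big/D(\mu,s(\lambda)).
\end{equation}

\begin{proposition}\label{sameD}
Two sets $K$ and $\Kt$ are isophasal if and only if $D=\widetilde D$ for all small $\mu$ and all $s$.
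\end{proposition}

{\em Proof.} Sufficiency follows from (\ref{BK}), since both phases tend to $0$ with $\lambda$. For necessity put
\[
\Phi(\mu,s):=D(\mu,s-\imath/2)\widetilde D(\mu,s)-\widetilde D(\mu,s-\imath/2)D(\mu,s).
\]
Then $\Phi(\lambda/4,s(\lambda))=0$ for small $\lambda>0$. Continue this identity around $\lambda=0$. It shows that $\Phi(\mu,\cdot)$ vanishes on $s(\lambda)+(\imath/2)\mathbb{Z}$. By (\ref{growth}) and Jensen's formula, $\Phi(\mu,\cdot)\equiv0$.

Thus $D/\widetilde D$ has period $\imath/2$ in $s$. For $\mu>0$ its zeros and poles are real, because $M$ and $\widetilde M$ are self-adjoint. So it has none. The nonzero eigenvalues of $M$ and $\widetilde M$ then coincide with multiplicity, and $D=\widetilde D$.
\qed

\section{Logarithmic potential theory and the leading coefficients}

Suppose first that $K$ and $Y$ are connected. The Faber polynomials $F_m(z)=z^m-mb_0z^{m-1}+\cdots$ satisfy $F_0=1$ and
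\[
F_m(\Psi(w))=w^m+\sum_{l\geq1}c_{ml}w^{-l},\qquad g_{ml}=\sqrt{l/m}\;c_{ml}\qquad(m\geq1).
\]
In particular $g_{1l}=\sqrt l\,b_l$. Grunsky's inequality states that $\|g\|\leq1$ on $\ell^2$; see \cite{Po} Chapter 3. If $\Psi$ is univalent for $|w|>r$, apply it to $\Psi(rw)/r$ to obtain
\begin{equation}\label{decay}
\|g\|\leq r^2,\qquad\sum_l|g_{ml}|^2\leq r^{2m}.
\end{equation}
The formula for the determinant of a rank-one perturbation gives, when $d_{p,n-1}>0$,
\begin{equation}\label{ratio}
1-\frac{d_{p,n}}{d_{p,n-1}}=x^*\big(I-g_{(p,n-1)}g_{(p,n-1)}^*\big)^{-1}x,\qquad x:=(g_{mn})_{1\leq m\leq p}.
\end{equation}

\begin{lemma}\label{minors}
If $K$ and $Y$ are connected and $\mathcal{I}=\{-p,\ldots,n\}$ with $p,n\geq0$, then
\[
\det P_{\mathcal{I}}(0)=(4\pi)^{p+n}\,p!\,n!\;d_{p,n}.
\]
\end{lemma}

{\em Proof.} The matrix $P(0)$ represents the form $[h,h']:=\langle Q_0^{-1}h,\bar h'\rangle$ on harmonic polynomials. Since $Q_0^{-1}1=\omega$, we have $[1,1]=1$.

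For $m\geq1$ let $u:=w^m-\bar w^{-m}$ on $Y$ and $u:=0$ on $K$. By conformal invariance of the Dirichlet integral, $u$ lies in $H^1_{\rm loc}$ and vanishes on $K$. So $f:=\Delta u\in\X$. As $F_m-u\to0$ at infinity, $f$ has mass zero and $Q_0f=F_m-u$. Thus $f=Q_0^{-1}F_m$. Green's formula on a curve $|w|=R$ gives
\[
[F_m,1]=0,\qquad[F_m,F_l]=4\pi m\,\delta_{ml},\qquad[F_m,\bar F_l]=4\pi m\,c_{lm}=4\pi\sqrt{ml}\,g_{ml}.
\]
The passage from monomials to $1,F_1,\ldots,F_n,\bar F_1,\ldots,\bar F_p$ is unitriangular, and the result follows.
\qed

\begin{lemma}\label{connected}
Let $Y$ be connected, with $K$ otherwise arbitrary. If $\det P_{\{0,1\}}(0)=4\pi$, then $K$ is the union of a polar set and a continuum with connected complement.
\end{lemma}

{\em Proof.} Put $h:=z-\int z\,d\omega$, $f:=Q_0^{-1}h$ and $U:=kf$. Then $f$ has mass zero and $U-h$ vanishes on $K$. The determinant in question is $\beta:=\langle f,\bar z\rangle$, and $\partial_{\bar z}U=-\beta/(4\pi\bar z^2)+\cdots$ at infinity.

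Let $\varphi=\varphi_2z^{-2}+\cdots$ be holomorphic and square integrable in $Y$. By Stokes' theorem,
\[
\int_Y\varphi\,\partial_{\bar z}U=\lim_{R\to\infty}\frac{1}{2\imath}\oint_{|z|=R}(U-h)\,\varphi\,dz=-\pi\varphi_2 .
\]
So $-\overline{\partial_{\bar z}U}/\pi$ reproduces the coefficient $\varphi_2$. Hence the Bergman kernel of $\Omega:=Y\cup\{\infty\}$ at $\infty$, in the coordinate $1/z$, is $B=\beta/4\pi^2$.

Suita's inequality \cite{Bl} says that $\pi B\geq(\mathrm{cap}\,K)^2$. By Guan and Zhou \cite{GZ}, equality holds only if $\Omega$ is conformally equivalent to a disc with a relatively closed polar set removed. Here equality holds. Polar sets are removable for bounded holomorphic functions, so the conformal map extends univalently to the whole disc. The complement of its image is the required continuum.
\qed

\begin{proposition}\label{leading}
Let $K$ be an analytic obstacle and let $\Kt$ be isophasal to $K$. Then $\fl(\Kt)$ is the union of an analytic obstacle and a polar set. This obstacle satisfies $\widetilde d_{n,n}=d_{n,n}$ for all $n$.
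\end{proposition}

{\em Proof.} Replace $\Kt$ by $\fl(\Kt)$. By Proposition \ref{sameD}, $D=\widetilde D$. The coefficient of $s^2\mu$ in (\ref{D}) is $2\det P_{\{0,1\}}(0)$, which equals $8\pi$ for $K$. By Lemma \ref{connected} we may remove a polar set and take $\Kt$ to be connected.

Lemma \ref{minors} now applies to both sets. The coefficients of $s^{2n+1}\mu^{n(n+1)}$ and $s^{2n}\mu^{n^2}$ in (\ref{D}) are universal positive multiples of $d_{n,n}$ and $d_{n,n-1}$. So these numbers are the same for $K$ and $\Kt$, and they are positive by (\ref{decay}). Use (\ref{ratio}) with $p=n$ for both sets:
\[
\sum_{m\leq n}|\widetilde g_{mn}|^2\leq1-\frac{d_{n,n}}{d_{n,n-1}}\leq\frac{r^{2n}}{1-r^4}.
\]
By symmetry, $|\widetilde g_{ml}|\leq Cr^{(m+l)/2}$. The series (\ref{grunsky}) for $\widetilde\Psi$ thus converges for $|w|,|w'|>r^{1/2}$, and $\widetilde\Psi$ extends univalently to that region.
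\qed

\section{A lemma on meromorphic functions}

Call a sequence indexed by $n$ {\em negligible} if it is $O(\rho^n)$ for some $\rho<1$. Let $\M$ be the class of meromorphic functions $f(\nu)$ on $\mathbb{C}$ with three properties:
\begin{itemize}
\item the poles lie in $\mathbb{Z}$ and have bounded order;
\item the coefficients of the principal part at $j$ are $O(\rho^{|j|})$ for some $\rho<1$;
\item $f$ grows at most polynomially on the set $\mathrm{dist}(\nu,\mathbb{Z})\geq1/4$.
\end{itemize}
Write $f[n]$ for the constant term in the Laurent expansion of $f$ at $\nu=n$.

\begin{lemma}\label{M}
\begin{itemize}
\item[{\it (i)}] $\M$ is an algebra. For $f,f'\in\M$ the sequence $f[n]$ is polynomially bounded, and $(ff')[n]-f[n]f'[n]$ is negligible.
\item[{\it (ii)}] Suppose that $\sum_{j\in\mathbb{Z}^q}|c(j)|\,\kappa^{\max|j_i|}<\infty$ for some $\kappa>1$. Then
\[
f(\nu):=\sum_jc(j)\prod_{i=1}^q(\nu+j_i)^{-1}
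\]
belongs to $\M$. Up to a negligible error, $f[n]$ is the value of this sum at $\nu=n$ with the singular terms omitted.
\item[{\it (iii)}] If $f\in\M$ and $f[n]$ is negligible, then $f=0$.
\end{itemize}
\end{lemma}

{\em Proof.} Items {\it (i)} and {\it (ii)} follow from Cauchy's estimates on the circles $|\nu-n|=1/2$. For {\it (ii)}, note that the terms which are singular at $n$ have total weight $O(\kappa^{-|n|})$.

For {\it (iii)}, Liouville's theorem gives
\[
f(\nu)=f_0(\nu)+\sum_{l=1}^{l_0}\sum_{j\in\mathbb{Z}}c_{jl}\,(\nu+j)^{-l}
\]
with $f_0$ a polynomial. Put $E(x):=\sum_lx^{l-1}E_l(x)/(l-1)!$, where $E_l(x):=\sum_jc_{jl}e^{-jx}$. These functions are holomorphic in a strip about the imaginary axis. As $n\to\infty$, the sequence $f[n]$ has the asymptotic expansion $f_0(n)+\sum_{i\geq0}E^{(i)}(0)\,n^{-i-1}$. Hence $f_0=0$ and $E=0$. Each $E_l$ has period $2\pi\imath$, so each $E_l$ vanishes, and with it each $c_{jl}$.
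\qed

\section{Construction of an interpolating determinant}

In this section and the next, $K$ is an analytic obstacle, translated so that $0$ is an interior point. Fix $J\in\mathbb{N}$. {\em All functions and scalars are polynomials in $\mu$, and we compute modulo $\mu^{J+1}$.} Estimates refer to each coefficient separately, with constants that may depend on $J$.

{\em Twisted waves.} Regard functions on $\partial K$ as functions of $w$ on the unit circle, with $z=\Psi(w)$. Let $\W$ be the Banach algebra of series $\sum a_jw^j$ with norm $\sum|a_j|\kappa^{|j|}$. It is closed under complex conjugation. We take $\kappa>1$ so close to $1$ that $\Psi$, $\Psi'$, $\Psi'/\Psi$ and $\log(z/w)$ belong to $\W$.

For $\nu\in\mathbb{C}\setminus\mathbb{Z}$ let $\W^\nu:=w^\nu\W$, normed by $\|w^\nu a\|:=\|a\|$. Let $\Pi_{<L}$ be the projection onto the closed span $\W^\nu_{<L}$ of the $w^{\nu+j}$ with $j<L$, and similarly for other inequalities. Set $\Lambda w^{\nu+j}:=w^{\nu+j}/(\nu+j)$. The operators
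\[
I_+a:=\Lambda(w\Psi'a),\qquad I_-a:=-\Lambda(\overline{w\Psi'}\,a)
\]
are the primitives along $\partial K$ with respect to $z$ and $\bar z$. The first raises the greatest exponent by at most one, and the second lowers the least exponent by at most one. Put
\[
V_+:=\sum_{i=0}^J\frac{(-\mu\bar z)^i}{i!}I_+^i,\qquad V_-:=\sum_{i=0}^J\frac{(-\mu z)^i}{i!}I_-^i .
\]
For $a=\nu+j$ define $z^a:=w^ae^{a\log(z/w)}$ and $\bar z^{-a}:=w^ae^{-a\overline{\log(z/w)}}$. Then $z^a\in w^a+\W^\nu_{<j}$ and $\bar z^{-a}\in w^a+\W^\nu_{>j}$, and each Fourier coefficient of these functions is a polynomial in $\nu$. Moreover
\begin{equation}\label{waves}
v_a^+:=V_+z^a=z^a\sum_{i=0}^J\frac{(-\mu|z|^2)^i}{i!\,(1+a)_i},\qquad
v_a^-:=V_-\bar z^{-a}=\bar z^{-a}\sum_{i=0}^J\frac{(-\mu|z|^2)^i}{i!\,(1-a)_i}.
\end{equation}

{\em The determinant.} Introduce the rational functions
\[
\sigma_j(\nu):=\frac{\Gamma(\nu+j+1)\,\Gamma(\nu+j)}{\Gamma(\nu+1)\,\Gamma(\nu)}\qquad(j\in\mathbb{Z}).
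\]
For $\tau\neq0$ put
\[
C_j:=\left\{\begin{array}{ll}
v^+_{\nu+j}-\tau\,\mu^{-j}\sigma_j\,v^-_{\nu+j}&\text{ for }j\leq0,\\[1mm]
v^-_{\nu+j}-\tau^{-1}\mu^{j}\sigma_j^{-1}\,v^+_{\nu+j}&\text{ for }j>0.
\end{array}\right.
\]
For $L\geq J$ let $\mathscr{N}_L:=V_+\W^\nu_{<-L}+V_-\W^\nu_{>L}$. The operator
\[
T_L:=V_+\Pi_{<-L}+\Pi_{[-L,L]}+V_-\Pi_{>L}=I+O(\mu)
\]
is invertible. So $\pi_L:=\Pi_{[-L,L]}T_L^{-1}$ gives the coordinates of $\W^\nu/\mathscr{N}_L$ in the basis $w^{\nu+j}$, $|j|\leq L$. Define
\[
\chi_L(\nu,\tau):=\det(\pi_LC_j)_{|j|\leq L}.
\]

We also need a reduced form. The vectors $\pi_Jv^-_{\nu+i}$ with $|i|\leq J$ form a basis, which is unitriangular at $\mu=0$. Write $\pi_Jv^+_{\nu+j}=\sum_iS_{ij}(\nu)\,\pi_Jv^-_{\nu+i}$. Equivalently, let $(A,B)$ be the unique solution of
\begin{equation}\label{twisted}
V_+A=V_-B,\qquad A\in z^{\nu+j}+\W^\nu_{<-J},\qquad B\in\W^\nu_{\geq-J}.
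\end{equation}
Then $B\in\sum_{|i|\leq J}S_{ij}\,\bar z^{-\nu-i}+\W^\nu_{>J}$. With $e_j$ the standard basis, let $\Theta(\nu,\tau)$ be the determinant with columns
\begin{equation}\label{pattern}
Se_j-\tau\mu^{-j}\sigma_je_j\quad(-J\leq j\leq0),\qquad e_j-\tau^{-1}\mu^j\sigma_j^{-1}Se_j\quad(0<j\leq J).
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[{\it (i)}] $\Theta=1-\tau+O(\mu)$, and $\chi_L=u_L\Theta$ where $u_L=1+O(\mu)$ does not depend on $\tau$.
\item[{\it (ii)}] The coefficients of $S_{ij}$ and of $\Theta(\cdot,\tau)$ belong to $\M$.
\item[{\it (iii)}] Solve (\ref{twisted}) at $\nu=n\in\mathbb{N}$, with the convention $\Lambda1:=0$. The solution has polynomially bounded norm in $\W^n$. The numbers $S_{ij}$ read off from it differ negligibly from $S_{ij}[n]$.
\end{itemize}
\end{lemma}

{\em Proof.} {\it (i)} At $\mu=0$ the columns $C_j$ are $z^{\nu+j}$ for $j<0$, $z^\nu-\tau\bar z^{-\nu}$ for $j=0$, and $\bar z^{-\nu-j}$ for $j>0$. By triangularity, $\chi_L=1-\tau+O(\mu)$. Next, $\chi_J=\det(\pi_Jv^-_{\nu+i})\,\Theta$.

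For $L\geq J$ we have $C_{-L-1}=v^+_{\nu-L-1}$ and $C_{L+1}=v^-_{\nu+L+1}$. These do not depend on $\tau$, and they form a basis of $\mathscr{N}_L/\mathscr{N}_{L+1}$. So $\chi_{L+1}/\chi_L$ is $1+O(\mu)$ and does not depend on $\tau$.

{\it (ii)}, {\it (iii)} Modulo $\W^\nu_{<-J}$, the function $z^{\nu+j}$ is a finite combination of the $w^{\nu+i}$ with coefficients polynomial in $\nu$. Solve (\ref{twisted}) by the terminating Neumann series for $V_+\Pi_{<-J}-V_-\Pi_{\geq-J}$. Each Fourier coefficient of $B$ is then a finite combination, with polynomial coefficients, of matrix elements of products of $\Lambda$, projections and multiplications by members of $\W$.

Expand each multiplier in its Fourier series. A matrix element becomes a sum over paths of exponents. Every exponent visited is at most $J$ plus the total length of the jumps in modulus, so Lemma \ref{M} {\it (ii)} applies. The $S_{ij}$ are polynomial combinations of finitely many Fourier coefficients of $B$. Finally, at $\nu=n$ all the operators involved are bounded on $\W^n$ uniformly in $n$.
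\qed

{\em The poles.} We now put $\nu=n+\varepsilon$ and expand in $\mu$ and $\varepsilon$.

\begin{proposition}\label{poles}
Let $n>p\geq1$, $J\geq p(p+1)$ and $L=n+J$. Give the monomial $\mu^i\varepsilon^l$ the weight $i+(p+1/2)\,l$. Then
\[
\chi_L(n+\varepsilon,\tau)=c_p\,\mu^{p(p+1)/2}\varepsilon^{-p}\,\big(d_{p,n}-\tau\,d_{p,n-1}\big)+\text{terms of greater weight},
\]
where $c_p\neq0$ depends only on $p$.
\end{proposition}

{\em Proof.} In $T_L$ the operator $V_+$ acts on exponents below $\varepsilon-J$, and $V_-$ acts on exponents above $\varepsilon+J$. Neither reaches the exponent $\varepsilon$. So $\pi_L$ is holomorphic at $\varepsilon=0$. All the poles thus come from $\sigma_j$ and from the scalar coefficients in (\ref{waves}).

Write $m=n+j$. The wave $v^-_{\varepsilon+m}$ is regular for $m\leq0$. For $m\geq1$ it has a simple pole, which first occurs at order $\mu^m$. The wave $v^+_{\varepsilon+m}$ is regular for $m\geq0$. For $m=-q<0$ it has a simple pole, whose first term is
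\begin{equation}\label{residue}
-\frac{\mu^q}{\varepsilon}\,\frac{\bar z^q}{q!\,(q-1)!}.
\end{equation}
The factor $\sigma_j$ is regular and nonzero for $m\geq1$. It has a simple pole for $m=0$ and a double pole for $m<0$. Since $n>p+1/2$, the part of least weight in each column is as follows.
\begin{itemize}
\item For $m>n$ the pole terms have weight at least $m-p-1/2>0$. The least part is $\bar z^{-m}$.
\item For $0\leq m\leq n$ the pole terms have weight at least $n-p-1/2>0$. The least part is $z^m$ if $m<n$, and $z^n-\tau\bar z^{-n}$ if $m=n$.
\item For $m=-q<0$ the terms containing $\tau$ have weight at least $n+q-2p-1$. This exceeds the weight $q-p-1/2$ of (\ref{residue}). The least part is (\ref{residue}) if $q\leq p$, and $z^{-q}$ if $q>p$.
\end{itemize}

It remains to evaluate the determinant of the Fourier coefficients of these least parts, on the modes $-J,\ldots,2n+J$. By triangularity, the columns $z^{-q}$ with $q>p$ and $\bar z^{-m}$ with $m>n$ remove the modes outside $[-p,n]$. After unitriangular column operations, the other columns are constant multiples of
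\[
\bar F_p,\ldots,\bar F_1,\ 1,\ F_1,\ldots,F_{n-1},\ F_n-\tau w^n .
\]
On the modes $[-p,n]$, the determinant of $\bar F_p,\ldots,F_n$ is
\[
\det\Big(\delta_{mm'}-\sum_{l\leq n}\bar c_{ml}\,c_{lm'}\Big)_{1\leq m,m'\leq p}=d_{p,n}.
\]
The cofactor of its last diagonal entry is $d_{p,n-1}$.
\qed

\section{Asymptotics of the scattering determinant}

Let $n>3J$ and put $n_0:=n-J$. The block $(P_{lm})_{|l|,|m|<n_0}$ is invertible at $\mu=0$. Take its Schur complement in $P$, restrict it to the indices $n_0\leq|l|,|m|\leq n+J$, and divide row $l$ by $4\pi|l|$. Call the resulting matrix $\Sigma$. We first describe $\Sigma$ by a boundary value problem.

Let $\V$ be the linear map on harmonic polynomials with $\V z^m=v_m$ and $\V\bar z^m=v_{-m}$. If $h$ is holomorphic, then
\[
\V h=\sum_{i=0}^J\frac{(-\mu\bar z)^i}{i!}I_0^ih,
\]
where $I_0$ is the primitive vanishing at $0$. If $B$ is antiholomorphic in $Y$ and $O(|z|^{-n_0})$ at infinity, put
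\[
\V_\infty B:=\sum_{i=0}^J\frac{(-\mu z)^i}{i!}I_\infty^iB,
\]
where $I_\infty$ is the primitive in $\bar z$ vanishing at infinity. Use the conjugate formula for holomorphic $B$, and extend by linearity to harmonic $B$. Both $\V h$ and $\V_\infty B$ are annihilated by $\Delta+4\mu$.

\begin{lemma}\label{bvp}
Let $n_0\leq m\leq n+J$. Consider pairs $(h,B)$ in which $h-z^m$ is a harmonic polynomial of degree less than $n_0$, and $B$ is harmonic in $Y$ with $H^{1/2}$ boundary values and is $O(|z|^{-n_0})$ at infinity.
\begin{itemize}
\item[{\it (i)}] Exactly one pair satisfies $\V h=\V_\infty B$ on $\partial K$. For this pair, $\Sigma_{lm}$ is the coefficient in $B$ of $\bar z^{-l}$ if $l>0$, and of $z^l$ if $l<0$.
\item[{\it (ii)}] If $\V h-\V_\infty B$ is negligible in $H^{1/2}(\partial K)$, then these coefficients of $B$ differ negligibly from $\Sigma_{lm}$.
\end{itemize}
\end{lemma}

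{\em Proof.} Put $F_{-l}:=\bar F_l$. Parametrise the pairs by
\[
h=z^m+\sum_{|l|<n_0}x_lF_l,\qquad B|_{\partial K}=-\sum_{|l|\geq n_0}x_lw^l,
\]
with the $H^{1/2}$ norm $(|x_0|^2+\sum|l||x_l|^2)^{1/2}$. The equation takes the form $\sum_i\mu^i\mathscr{T}_ix=-v_m$. The operators $\mathscr{T}_i$ are bounded uniformly in $n$, and $\|\mathscr{T}_0-I\|\leq\|g\|\leq r^2$. So the equation has a unique solution, and the inverse operator is bounded uniformly in $n$. The coefficients of $B$ in question are combinations of boundedly many $x_l$, with factors that are polynomial in $n$. Thus {\it (ii)} follows once $\Sigma_{lm}$ is identified.

Let $U:=\V h$ on $K$ and $U:=\V_\infty B$ on $Y$. Then $U\in H^1_{\rm loc}$, and $f:=-(\Delta+4\mu)U$ lies in $\X$. By Green's formula, $Q_\mu f-U$ is an integral over a circle of large radius $R$. Its coefficients are $O(R^{2J-n_0}\log R)$, so it vanishes. Hence $f=Q_\mu^{-1}\V h$.

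Green's formula also gives
\[
\langle f,v_{-l}\rangle=\oint_{|z|=R}\big(U\,\partial_Rv_{-l}-v_{-l}\,\partial_RU\big).
\]
This is zero for $|l|<n_0$, since $U$ has no such angular mode. For $|l|\geq n_0$ it is a polynomial in $R$ that does not depend on $R$. So it equals its constant term, which is $4\pi|l|$ times the stated coefficient of $B$. By the definition of the Schur complement, that coefficient is $\Sigma_{lm}$.
\qed

\begin{lemma}\label{compare}
For $|i|,|j|\leq J$, both $\Sigma_{n+i,\,n+j}-S_{ij}[n]$ and $\Sigma_{-n-i,\,n+j}$ are negligible.
\end{lemma}

{\em Proof.} Let $(A,B)$ be the solution in Lemma \ref{basic} {\it (iii)}. The function $B$ contains only powers $w^l=\bar w^{-l}$ with $l\geq n_0$. So it extends antiholomorphically to $Y$, and $V_-B=\V_\infty B$.

Let $\mathscr{F}$ be the Cauchy integral over $\partial K$, evaluated inside $K$. It sends $w^l$ to $F_l$ for $l\geq0$, and to $0$ for $l<0$. Let $a\in\W^n$ have polynomially bounded norm. Then $\mathscr{F}a-a$ is negligible in $H^{1/2}(\partial K)$, by (\ref{decay}). The value
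\[
(\mathscr{F}a)(0)=\frac{1}{2\pi\imath}\oint a\,\frac{\Psi'}{\Psi}\,dw
\]
is also negligible, because $\Psi'/\Psi\in\W$.

The derivative of $I_+a$ with respect to $z$ is $a$ plus a multiple of $1/(w\Psi')$. The operator $\mathscr{F}$ annihilates the latter function and commutes with $d/dz$. Therefore
\[
I_0\mathscr{F}a=\mathscr{F}I_+a-(\mathscr{F}I_+a)(0).
\]
By induction on $i\leq J$, the difference $I_0^i\mathscr{F}A-I_+^iA$ is negligible in $H^{1/2}(\partial K)$.

Now $h:=\mathscr{F}A$ is $z^{n+j}$ plus a polynomial of degree less than $n_0$. We have shown that $\V h-\V_\infty B=\V h-V_+A$ is negligible. Apply Lemma \ref{bvp} {\it (ii)} and Lemma \ref{basic} {\it (iii)}.
\qed

\begin{proposition}\label{interpolation}
Let $K$ and $\Kt$ be isophasal analytic obstacles. For real $\tau,\tau'\notin\{0,1\}$ and all $\nu\notin\mathbb{Z}$,
\begin{equation}\label{cross}
\Theta(\nu,\tau)\,\widetilde\Theta(\nu,\tau')=\Theta(\nu,\tau')\,\widetilde\Theta(\nu,\tau).
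\end{equation}
\end{proposition}

{\em Proof.} In (\ref{D}) substitute $s=-n!\,(n-1)!/(4\pi\tau\mu^n)$, and put $y_m:=s\mu^{|m|}/(|m|!)^2$. For $j=|m|-n$ and $m\neq0$,
\[
y_m^{-1}=-4\pi|m|\,\tau\,\mu^{-j}\sigma_j(n).
\]
Let $D_n(\tau):=D(\mu,s)/\prod_{|m|\leq n}y_m$. Every term of (\ref{D}) now carries a non-negative power of $\mu$, so $D_n(\tau)$ is a power series in $\mu$. By Proposition \ref{sameD} it is the same for $K$ and $\Kt$.

Modulo $\mu^{J+1}$, the series $D_n(\tau)$ is the determinant indexed by $|m|\leq n+J$ with columns
\[
Pe_m+y_m^{-1}e_m\quad(|m|\leq n),\qquad e_m+y_mPe_m\quad(|m|>n).
\]
Here $y_m^{-1}$ vanishes for $|m|<n_0$. Eliminate these indices, and rescale rows and columns by constants. This gives $D_n(\tau)=u_nZ_n(\tau)$, where $u_n$ is invertible and does not depend on $\tau$. The determinant $Z_n(\tau)$ has the columns (\ref{pattern}), with $\Sigma$ in place of $S$, $j=|m|-n$ and $\nu=n$.

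By Lemma \ref{compare}, $\Sigma$ is block diagonal up to a negligible error. Its two blocks are complex conjugates of each other. The determinant formed from either block is real, because $P$ is Hermitian and $\tau$ is real. So Lemma \ref{compare} and Lemma \ref{M} {\it (i)} show that $Z_n(\tau)-\Theta(\cdot,\tau)^2[n]$ is negligible.

From $u_nZ_n(\tau)=\widetilde u_n\widetilde Z_n(\tau)$ we obtain
\[
Z_n(\tau)\widetilde Z_n(\tau')=Z_n(\tau')\widetilde Z_n(\tau).
\]
By Lemma \ref{M} {\it (i)} and {\it (iii)}, the squares of the two sides of (\ref{cross}) are equal. Both sides reduce to $(1-\tau)(1-\tau')\neq0$ at $\mu=0$, so they are themselves equal.
\qed

{\em Proof of Theorem \ref{invariants}.} By Proposition \ref{leading} we may take $\Kt$ to be an analytic obstacle. Translate each set so that $0$ is an interior point; this changes neither its phase nor its Grunsky matrix.

Let $n>p\geq1$, $J=p(p+1)$ and $L=n+J$. By Lemma \ref{basic} {\it (i)}, the identity (\ref{cross}) also holds for $\chi_L$ and $\widetilde\chi_L$. Put $\nu=n+\varepsilon$ and compare the coefficients of $\mu^{p(p+1)}\varepsilon^{-2p}$. By Proposition \ref{poles}, the product
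\[
(d_{p,n}-\tau d_{p,n-1})\,(\widetilde d_{p,n}-\tau'\widetilde d_{p,n-1})
\]
is symmetric in $\tau$ and $\tau'$. Hence $\widetilde d_{p,n}/d_{p,n}=\widetilde d_{p,n-1}/d_{p,n-1}$. This ratio is $1$ at $n=p$ by Proposition \ref{leading}, and so it is $1$ for all $n\geq p$. The case $n<p$ follows by symmetry. Finally, $d_{1,n}=1-\sum_{j\leq n}j|b_j|^2$.
\qed

\section{Recovery of the conformal map}

Write $[x^l]f$ for the coefficient of $x^l$ in a power series $f$. If $f(0)=1$, then $[x^l]f^p$ is a polynomial in $p$.

\begin{lemma}\label{retrieval}
Let $f$ and $\widetilde f$ be power series with constant term $1$, and let $[x]f\neq0$. Suppose that $|[x^l]f^p|=|[x^l]\widetilde f^p|$ for all real $p$ and all $l\leq l_0$. Then, modulo $x^{l_0+1}$, the series $\widetilde f$ arises from $f$ by a substitution $x\mapsto e^{\imath\theta}x$, possibly followed by conjugation of the coefficients.
\end{lemma}

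{\em Proof.} Write $u=\log f=\sum u_lx^l$, and likewise for $\widetilde u$. After rotating both series we have $u_1=\widetilde u_1>0$. Suppose that $u_i=\widetilde u_i$ for $i<l$, where $2\leq l\leq l_0$. In
\[
[x^l]f^p=p\,u_l+\sum_{q=2}^l\frac{p^q}{q!}\,[x^l]u^q
\]
the sum involves only $u_1,\ldots,u_{l-1}$. Compare powers of $p$ in the squared moduli to get
\[
|u_l|=|\widetilde u_l|,\qquad\Re\big\{\overline{(u_l-\widetilde u_l)}\;[x^l]u^q\big\}=0\qquad(2\leq q\leq l).
\]
The case $q=l$ gives $\Re u_l=\Re\widetilde u_l$.

If $u_1,\ldots,u_{l-1}$ are all real, we obtain $\widetilde u_l=u_l$ after conjugating $\widetilde f$ if necessary. Otherwise let $u_i$ be the first of them that is not real, and take $q=l-i+1$. Then $[x^l]u^q$ is $q\,u_1^{q-1}u_i$ plus a real number, so it is not real. Again $\widetilde u_l=u_l$.
\qed

{\em Proof of Theorem \ref{explicit}.} The obstacle $K$ is analytic. Let $\Kt$ be isophasal to it. By Theorem \ref{invariants} we may take $\Kt$ to be analytic, with $\widetilde d_{p,n}=d_{p,n}$ and $|\widetilde b_j|=|b_j|$. Translate so that $b_0=\widetilde b_0=0$. In case {\it (i)} only $b_1$ can be nonzero, and the result follows.

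In case {\it (ii)} write
\[
\Psi(w)=b_Nw^{-N}f(w),\qquad f(w)=1+\frac{b_{N-1}}{b_N}\,w+\cdots+\frac{1}{b_N}\,w^{N+1},
\]
and define $\widetilde f$ in the same way. Put $q_l(p):=[w^l]f^p$, with $q_l=0$ for $l<0$. Since $b_0=0$, the polynomial $F_m(z)-z^m$ has degree at most $m-2$. Hence, for large $m$,
\[
c_{m,\,mN-l}=b_N^m\,q_l(m)\qquad(l<2N).
\]

Fix $l$ with $0\leq l\leq N+1$, so that $l<2N$. Let $n=pN-l$ with $p\to\infty$. The vector $x$ in (\ref{ratio}) then has nonzero entries only at $m=p-1$ and $m=p$. With $G:=g_{(p,n-1)}$ we have
\[
(I-GG^*)^{-1}=I+G(I-G^*G)^{-1}G^*.
\]
By (\ref{decay}), the last two rows of $G$ have norm $O(r^p)$. Therefore
\[
|b_N|^{-2p}\Big(1-\frac{d_{p,n}}{d_{p,n-1}}\Big)=\frac np\,|q_l(p)|^2+\frac{n}{p-1}\,\frac{|q_{l-N}(p-1)|^2}{|b_N|^2}+O(\rho^p)
\]
for some $\rho<1$. The left-hand side is the same for $K$ and $\Kt$. Two rational functions of $p$ whose difference is $O(\rho^p)$ at the integers coincide. By induction on $l$ we conclude that $|q_l(p)|=|\widetilde q_l(p)|$ for all real $p$ and all $l\leq N+1$.

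Both $f$ and $\widetilde f$ are polynomials in $x=w^e$, and $[x]f=b_{N-e}/b_N\neq0$. Apply Lemma \ref{retrieval}. After reflecting $\Kt$ in the real axis if necessary, $\widetilde f(w)=f(e^{\imath\theta}w)$ for some real $\theta$. The top coefficient gives $\widetilde b_N=e^{-\imath(N+1)\theta}b_N$. Thus $\widetilde\Psi(w)=e^{-\imath\theta}\Psi(e^{\imath\theta}w)$, and $\Kt$ is a rotation of $K$.
\qed

\section{Generic obstacles and the pinned Wiener sausage}

\begin{lemma}\label{continuity}
Let $K_i$ and $K$ be continua of capacity one, with $K_i\to K$ in the Hausdorff metric. There is $\mu_0>0$ such that $D_{K_i}$ is holomorphic on $\{|\mu|<\mu_0\}\times\mathbb{C}$ for large $i$, and $D_{K_i}\to D_K$ there.
\end{lemma}

{\em Proof.} Let $\mathbb{B}$ be an open disc that contains all the sets well inside it. We use \v{S}ver\'ak's theorem (\cite{Sv}; see also \cite{HP} Chapter 3). For planar open sets whose complements converge in the Hausdorff metric and have boundedly many components, it gives strong convergence of the orthogonal projections onto the spaces $H^1_0$. So the projections of $H^1_0(\mathbb{B})$ onto $H^1_0(\mathbb{B}\setminus K_i)$ converge strongly to the projection onto $H^1_0(\mathbb{B}\setminus K)$. Passing to annihilators, the orthogonal projections $\Pi_i$ of $H^{-1}(\mathbb{B})$ onto $\X_{K_i}$ converge strongly to the projection $\Pi$ onto $\X_K$.

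On these subspaces $Q_\mu$ is represented by the compression of $I+C_\mu$, where $C_\mu$ is compact and entire in $\mu$. Thus $\Pi_iC_\mu\Pi_i\to\Pi C_\mu\Pi$ in norm, locally uniformly in $\mu$. The inverses of $I+\Pi_iC_\mu\Pi_i$ then exist and converge on a fixed disc. So the entries $P_{lm}$ converge, with a uniform bound $C^{|l|+|m|+1}$, and $M$ converges in trace norm.
\qed

{\em Proof of Theorem \ref{generic}.} Let $\mathscr{P}\subset\mathscr{O}$ consist of the obstacles for which $\Psi$ is a Laurent polynomial with $N\geq2$ and $b_{N-1}b_N\neq0$. Truncating $\Psi$ and perturbing the last two coefficients shows that $\mathscr{P}$ is dense. Its members are audible by Theorem \ref{explicit}.

Consider continua with connected complement, normalised so that $c=1$ and $b_0=0$. For two of them, let $\varrho(K,\Kt)$ be the minimum of $\sum_j2^{-j}|b_j-\widetilde b_j|$ over the rotations and reflections of $\Kt$. For $K\in\mathscr{O}$, let $\epsilon(K)$ be the supremum of $\varrho(K,\Kt)$ over all such $\Kt$ isophasal to $K$. The first paragraph of the proof of Proposition \ref{leading} uses only that $K$ and $Y$ are connected. It shows that $K$ is audible if $\epsilon(K)=0$.

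We claim that $\epsilon(K_i)\to0$ whenever $K_i\to K\in\mathscr{P}$. Let $\Kt_i$ be isophasal to $K_i$, with all sets normalised. The $\Kt_i$ lie in the disc $|z|\leq2$. Along a subsequence they converge in the Hausdorff metric to a continuum $\Kt$. By Carath\'eodory's kernel theorem, their maps converge locally uniformly to the map of $\fl(\Kt)$. In particular $\Kt$ has capacity one.

By Proposition \ref{sameD} and Lemma \ref{continuity}, $D_{\Kt}=D_K$, so $\Kt$ is isophasal to $K$. Since $K$ is audible, the continuum $\fl(\Kt)$ is congruent to $K$. As $|b_j|\leq1$ for normalised maps, $\varrho(K_i,\Kt_i)\to0$ along the subsequence. The claim follows.

For each $m\in\mathbb{N}$, the interior of $\{\epsilon<1/m\}$ therefore contains $\mathscr{P}$, and so it is open and dense. By Baire's theorem the intersection of these interiors is a dense $G_\delta$ set. On it $\epsilon=0$.
\qed

{\em Proof of Corollary \ref{sausage}.} By (\ref{trace}) and uniqueness for the Laplace transform, $\xi_{\Kt}=\xi_K$ almost everywhere. So $\fl(\Kt)$ is the union of a congruent copy of $K$ and a polar set. It follows that $\xi_{\fl(\Kt)}=\xi_K=\xi_{\Kt}$. The eigenvalue counting function of the bounded components of the complement of $\Kt$ must then vanish. Hence there are no such components, and $\Kt=\fl(\Kt)$.
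\qed

\end{document}
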